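\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\nc}{\newcommand}
\nc{\mc}{\mathcal}
\nc{\on}{\operatorname}
\nc{\C}{\mathbb{C}}
\nc{\R}{\mathbb{R}}
\nc{\Q}{\mathbb{Q}}
\nc{\Z}{\mathbb{Z}}
\nc{\Qb}{\overline{\mathbb{Q}}}
\nc{\Xb}{\overline{X}}
\nc{\Mb}{\overline{\mathfrak{M}}_{g,n}}
\nc{\Ngn}{\mathfrak{N}_{g,n}}
\nc{\NG}{\mathfrak{N}^{G}_{g,n}(\mathbf{m})}
\nc{\HG}{\mathcal{H}^{G}_{V}(\mathbb{M})}
\nc{\B}{\mathfrak{B}}
\nc{\End}{\on{End}}
\nc{\Hom}{\on{Hom}}
\nc{\Mod}{\on{Mod}}
\nc{\re}{\on{Re}}

\begin{document}

\title{Integrality of the orbifold Knizhnik--Zamolodchikov connection}
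\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a simple, self-contragredient, $C_2$--cofinite vertex
algebra of CFT type, and $G$ a finite group of automorphisms of
$V$. Szczesny's localization functor sends twisted $V$--modules to
twisted $D$--modules on the stack of pointed $G$--covers. We prove
that in every genus the composition factors of these $D$--modules have
projective monodromy defined over a ring of algebraic integers. For
rational $V$, the $D$--modules are direct factors of polarizable
variations of $\Z$--Hodge structure. The proof rests on the behavior
under cabling of the symmetric differentials attached to harmonic maps
into buildings.
\end{abstract}

\maketitle

\section{Introduction}

A conformal vertex algebra and a collection of its modules determine a
sheaf of conformal blocks on the moduli stack $\mathfrak{M}_{g,n}$ of
pointed curves. This sheaf carries the projectively flat
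Knizhnik--Zamolodchikov (KZ) connection (see \cite{FB}). The
connection is constructed infinitesimally, from the action of the
Virasoro algebra, and the construction gives no reason for its
monodromy to have any arithmetic structure.

For the WZW model such a structure is known, because the local systems
have other descriptions. They occur in the cohomology of configuration
spaces \cite{BFS,BFM}, and for $SO(3)$ at prime level skein theory
provides invariant lattices over cyclotomic integers \cite{GM}. A
general vertex algebra comes with no such model.

Let $G$ be a finite group of automorphisms of a vertex algebra
$V$. Frenkel and Szczesny \cite{FS} attached spaces of orbifold
coinvariants to $G$--covers of curves and collections $\mathbb{M}$ of
twisted $V$--modules. The main result of Szczesny \cite{Sz}, proved by
a $G$--equivariant Virasoro uniformization, is that these spaces are
the fibers of a twisted $D$--module $\HG$ on the stack of pointed
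$G$--covers. For affine algebras, its rank and boundary behavior have
since been determined in \cite{Da,HK,DsM}. For trivial $G$,
factorization is now known for strongly rational $V$ \cite{DGT,DW},
and more generally for $C_2$--cofinite $V$ \cite{GZ}. The work closest
to ours is that of Godfard \cite{Go1,Go2}, who proved that the local
systems of a modular fusion category are semisimple and underlie
complex variations of Hodge structure. As far as we know, integrality
has been established only where an explicit model is available. The
criterion of Esnault and Groechenig \cite{EG} requires cohomological
rigidity, which is not known for these local systems in general.

In this paper we strengthen the theorem of \cite{Sz} by showing that
$\HG$ is integral. Let $V$ be simple, self-contragredient,
$C_2$--cofinite and of CFT type. For every finite $G$, every genus and
every $\mathbb{M}$, we prove the following.
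\begin{enumerate}
\item The projective monodromy of each composition factor of $\HG$ is
represented by matrices over the ring of integers of a number field
(Theorem \ref{main}).
\item If $V$ is rational, then $\HG$, untwisted on the Hodge line
bundle, is a direct factor of a polarizable variation of $\Z$--Hodge
structure (Theorem \ref{hodge}).
\item The composition factors of $\End \HG$ define $\ell$--adic local
systems which descend to number fields (Theorem \ref{galois}).
\end{enumerate}
Statements (1) and (3) do not require rationality, and (1) appears to
be new even for trivial $G$ and rational $V$.

The method goes back to Gromov and Schoen \cite{GS}: a local system
which is not integral at a prime $p$ produces nonzero symmetric
differentials (see also \cite{Ka,BKT}). Moduli spaces of pointed
curves have many symmetric differentials, so this alone gives no
contradiction. The new step is to replace two marked points by
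clusters of $a$ and $n-a$ points. A differential of degree $k$ then
depends polynomially on $a$, with degree at most $k$. On the other
hand, factorization and the Perron--Frobenius theorem make it
asymptotically independent of $a$. These two facts force it to
vanish. The argument can be viewed as a higher degree form of the
determinant argument of Vafa and Anderson--Moore \cite{Va,AM}. It
settles the four-holed sphere and the one-holed torus, and the general
case is reduced to these through the one-dimensional strata of $\Mb$.

It is natural to expect that the composition factors of $\HG$ are of
geometric origin. We do not prove this. Statements (1)--(3) are
consequences that geometric origin would have. We also do not
construct Hodge structures when $V$ is not rational.

The paper is arranged as follows. Section \ref{VOA} collects what we
need about vertex algebras. Section \ref{Blocks} recalls the sheaves
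of orbifold conformal blocks and the factorization theorem. Section
\ref{Spectral} reviews harmonic maps into buildings and shows that the
resulting differentials specialize to the boundary. Section
\ref{Cabling} contains the cabling argument, and Section
\ref{Integrality} the proof of (1). Statements (2) and (3) are proved
in Section \ref{Structures}.

\section{Vertex algebras and twisted modules} \label{VOA}

We refer to \cite{FB,FS} for conformal vertex algebras and their
twisted modules. We assume that $V=\bigoplus_{n \geq 0}V_n$ with $\dim
V_n<\infty$ and $\dim V_0=1$ (CFT type). Modules, twisted or not, are
direct sums of finite-dimensional generalized eigenspaces of $L_0$,
with eigenvalues whose real parts are bounded below. We write $M'$ for
the contragredient of $M$, and $\mc{C}(V)$ for the category of
untwisted modules.

\begin{definition}
$V$ is \emph{strongly finite} if it is simple, $C_2$--cofinite, and
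isomorphic to $V'$ as a module. It is \emph{strongly rational} if it
is also rational.
\end{definition}

We use the following known results.

\begin{theorem} \label{known}
Let $V$ be strongly finite.
\begin{enumerate}
\item $\mc{C}(V)$ is a finite abelian category with a braided tensor
product $\boxtimes$ \cite{H1}. It is rigid \cite{Mc2} (\cite{H2} in
the rational case), so $\boxtimes$ is exact. The central charge and
the eigenvalues of $L_0$ on all modules are rational \cite{Mi1}.
\item If $G$ is a finite group of automorphisms of $V$, then $V^G$ is
strongly finite. It is strongly rational if $V$ is.
\end{enumerate}
\end{theorem}

In (2), simplicity is proved in \cite{DM}, and the invariant form of
$V$ restricts to a nondegenerate one on $V^G$. The $C_2$--cofiniteness
is \cite[Corollary 7.1]{R} (\cite{Mi2} for solvable $G$), and
rationality then follows from \cite[Corollary 4.23]{Mc1}.

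From now on $V$ is strongly finite and $U=V^G$. Let
$S_0=U,S_1,\dots,S_l$ be the simple $U$--modules, and let $Q$ be a
projective generator of $\mc{C}(U)$.

\begin{lemma} \label{PF}
Suppose $S_0$ is a composition factor of $W \in \mc{C}(U)$. There is
$d>0$ such that the limits
\[
w_i=\lim_{a \to \infty} d^{-a}\,[W^{\boxtimes a}:S_i]
\]
exist, and $w_i>0$ whenever $S_i$ is a composition factor of $W$.
\end{lemma}

\begin{proof}
Let $d$ and $d_i$ be the Frobenius--Perron dimensions of $W$ and
$S_i$. The real Grothendieck ring contains an element $\sum r_i[S_i]$,
with all $r_i>0$, on which $[W]$ acts by $d$ \cite[\S 3.3, \S
4.5]{EGNO}. Hence
\[
P_{ij}=[W \boxtimes S_i:S_j]\,\frac{d_j}{d\,d_i}
\]
is a stochastic matrix with the strictly positive stationary measure
$(r_id_i)$, and so all its states are recurrent. Its diagonal is
positive. Therefore $P^a$ converges, and the $(0,i)$ entry of the
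limit is positive whenever $P_{0i}>0$. Finally,
$(P^a)_{0i}=d^{-a}d_i\,[W^{\boxtimes a}:S_i]$.
\end{proof}

\section{Orbifold conformal blocks} \label{Blocks}

\subsection{The stack of pointed $G$--covers}

Let $n \geq 1$ and $2g-2+n>0$. Denote by $\Ngn$ the moduli space of
smooth $n$--pointed curves $(X,\mathbf{p})$ of genus $g$ with a
nonzero tangent vector at each $p_i$. It is a smooth quasi-projective
variety over $\Q$. Its fundamental group is the mapping class group
$\Mod(\Sigma)$ of a surface of genus $g$ with $n$ boundary circles.

A pointed $G$--cover $(C,X,\mathbf{p},\mathbf{q})$ is a $G$--cover $C
\to X$, unramified outside $\mathbf{p}$, with a point $q_i$ over each
$p_i$. Fix the monodromies $\mathbf{m}=(m_1,\dots,m_n)$ at the $q_i$,
and let $N_i$ be the order of $m_i$. Let $\NG$ classify such covers
with a nonzero tangent vector at each $q_i$. Taking $N_i$--th powers
of the tangent vectors gives a finite \'etale map
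\[
\eta:\NG \longrightarrow \Ngn .
\]

Let $\mathbb{M}=(M_1,\dots,M_n)$, where $M_i$ is an $m_i$--twisted
$V$--module. The construction of \cite[\S 7]{Sz} gives a twisted
$D$--module $\HG$ on $\NG$, whose fibers are the orbifold coinvariants
of \cite{FS}. In \cite{Sz}, $L_0$ is assumed semisimple on $M_i$ with
eigenvalues in $\frac{1}{N_i}\Z$. This is used only to integrate the
rescalings of the local coordinates, and is not needed once tangent
vectors are fixed. When it holds, our sheaf is the pullback of the one
in \cite{Sz} along a torus bundle, and has the same projective
monodromy.

The twist is by the $c/2$--th power of the Hodge line bundle $\lambda$
of $X$, where $c$ is the central charge \cite{BS}. Thus $\HG$ becomes
an ordinary $D$--module on the complement $\lambda^{\times}$ of the
zero section of $\lambda$.

Each $M_i$ is also an untwisted $U$--module. Let
$\mc{H}_U(\mathbb{M})$ be the corresponding sheaf of coinvariants on
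$\Ngn$.

\begin{lemma} \label{quotient}
There is a surjection of twisted $D$--modules
$\eta^*\mc{H}_U(\mathbb{M}) \to \HG$. Both are vector bundles of
finite rank.
\end{lemma}

\begin{proof}
After special coordinates $z_i$ at the $q_i$ are chosen, with
coordinates $z_i^{N_i}$ at the $p_i$, both sheaves are quotients of
$\bigotimes M_i \otimes \mc{O}$. The vertex algebra bundle of $U$ on
$X \setminus \mathbf{p}$ is a subbundle of the twist by $C$ of the
bundle of $V$. So the relations defining the first sheaf are among
those defining the second. The two connections are induced by the same
Virasoro operators. The first sheaf is coherent because $U$ is
$C_2$--cofinite \cite{DGK,GZ}, and a coherent sheaf with a projective
connection is locally free.
\end{proof}

\subsection{Factorization}

Let $\Sigma$ be a compact connected oriented surface with $n$
parametrized boundary circles, and let $M \in \mc{C}(U^{\otimes
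n})$. Denote by $Z(\Sigma;M)$ the space of conformal blocks of $U$,
dual to the space of coinvariants. If $M=\bigotimes M_i$, we say that
the $i$--th circle is labelled by $M_i$. We need the following
properties, established by Gui and Zhang \cite{GZ}. Property (Z3) is
their sewing-factorization theorem (Part III), together with the
projective flatness of sewing (Part II). For the rational case see
also \cite{DGT,DW}.

\begin{enumerate}
\item[(Z1)] $Z(\Sigma;M)$ is finite-dimensional, and is a left exact
contravariant functor of $M$. A central extension of $\Mod(\Sigma)$ by
$\Z$ acts on this functor, with $\Z$ acting by scalars. Mapping
classes permuting circles with equal labels act as well. The twist
about a boundary circle acts, up to a scalar, by the corresponding
operator $e^{\pm 2\pi i L_0}$.

\item[(Z2)] Capping a circle labelled by $U$ with a disk does not
change $Z$.

\item[(Z3)] Let $\Sigma$ be obtained by gluing a connected surface
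$\Sigma_1$ to a surface $\Sigma_2$ along $r$ circles. There is a
module $F \in \mc{C}(U^{\otimes r})$, the fusion product along
$\Sigma_2$ of the labels lying on $\Sigma_2$, such that $Z(\Sigma)$ is
isomorphic to $Z(\Sigma_1)$ with $F$ inserted at the $r$ circles. The
isomorphism intertwines the projective actions of $\Mod(\Sigma_1)$.

\item[(Z4)] $F$ is the tensor product of the fusion products along the
components of $\Sigma_2$. A component of genus $h$ with one glued
circle and labels $A_1,\dots,A_s$ contributes $A_1 \boxtimes \dots
\boxtimes A_s \boxtimes H^{\boxtimes h}$, naturally in the $A_i$. Here
$H$ is the fusion product along a one-holed torus.
\end{enumerate}

The space $\Hom(H,U')$ consists of the vacuum blocks on a torus, and
contains the trace over $U$. As $U' \cong U$ is simple, $S_0$ is a
composition factor of $H$.

A \emph{multitwist} is a product of powers of Dehn twists about
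disjoint curves. Curves parallel to the boundary are allowed.

\begin{lemma} \label{basic}
\begin{enumerate}
\item Multitwists act quasi-unipotently on $\End Z(\Sigma;M)$.
\item $Z(\Sigma;Q,A_2,\dots,A_n)$ is exact in each $A_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (Z3) with $\Sigma_1$ an annulus around a curve. The twist about
the curve then acts, up to a scalar, as $e^{\pm 2\pi i L_0}$, whose
eigenvalues are roots of unity. Twists about disjoint curves commute
on $\End Z$, and (1) follows.

Taking $\Sigma_1$ to be a collar of the first circle identifies the
space in (2) with $\Hom(A_2 \boxtimes \dots \boxtimes A_n \boxtimes
H^{\boxtimes g},Q')$. The module $Q'$ is injective and $\boxtimes$ is
exact.
\end{proof}

\section{Harmonic maps and symmetric differentials} \label{Spectral}

Fix a prime $p$ and an isomorphism of fields $\C \cong \Qb_p$. Every
complex representation of a finitely generated group is then defined
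over a finite extension $K$ of $\Q_p$, which we enlarge when
convenient.

\begin{definition}
A representation $\rho$ is \emph{$p$--bounded} if all eigenvalues of
all $\rho(\gamma)$ have $p$--adic absolute value $1$.
\end{definition}

This property depends only on the semisimplification $\rho^{ss}$, and
can be tested on a subgroup of finite index. It holds if and only if
$\rho^{ss}$ preserves a norm (see \cite{Ba}).

\subsection{The space of norms}

Let $\B$ be the space of ultrametric norms on $K^r$, that is, the
extended Bruhat--Tits building of $GL_r(K)$. Two norms $u,v$ have a
common orthogonal basis $(e_i)$. Let $\vec d(u,v) \in \R^r$ consist of
the numbers $\log (v(e_i)/u(e_i))$ in decreasing order. Its Euclidean
length is a complete CAT(0) metric on $\B$.

For decreasing vectors $\alpha,\beta$, write $\alpha \preceq \beta$ if
$\sum_{i \leq j}\alpha_i \leq \sum_{i \leq j}\beta_i$ for all $j$,
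with equality for $j=r$. This implies $|\alpha| \leq |\beta|$, with
equality only if $\alpha=\beta$. Writing $m$ for the midpoint, we have
\begin{align}
\vec d(u,w) &\preceq \vec d(u,v)+\vec d(v,w), \label{triangle}\\
\vec d\big(m(u_0,u_1),m(v_0,v_1)\big) &\preceq
\tfrac12\big(\vec d(u_0,v_0)+\vec d(u_1,v_1)\big). \label{convex}
\end{align}
Indeed, the first coordinate of $\vec d(u,v)$ is $\sup \log (v/u)$,
and $m(u_0,u_1)$ is the largest norm bounded by $\sqrt{u_0u_1}$. This
gives both inequalities for $j=1$. For the other partial sums, pass to
exterior powers.

We use the theory of harmonic maps to $\B$ from \cite{GS,KS}. A
harmonic map $u$ is locally Lipschitz. Outside a closed singular set
of Hausdorff codimension at least two, it locally takes values in an
apartment, where it has harmonic coordinates $u_1,\dots,u_r$
\cite{GS}. If the source is a complex manifold, we set on this regular
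locus
\[
\varphi_i=2\,\partial u_i, \qquad s_k(u)=\sum_{i=1}^r \varphi_i^{\,k}
\quad (k \geq 1).
\]
The \emph{speed} $a_u(\xi)$ of $u$ along a tangent vector $\xi$ at $x$
is the one-sided derivative of $\vec d(u(x),u(\cdot))$ along $\xi$. It
is the decreasing rearrangement of $(\re \varphi_i(\xi))_i$. The speed
determines $s_k(u)$, which is $2^k$ times the $(k,0)$--part of $\sum_i
(\re \varphi_i)^k$. Up to a constant, the energy density is the
average of $|a_u(\xi)|^2$ over unit vectors.

In the rest of this section $X$ is a smooth connected quasi-projective
variety. A \emph{good compactification} is a smooth projective $\Xb$
in which $D=\Xb \setminus X$ is a simple normal crossing divisor. A
local system on $X$ is \emph{quasi-unipotent} if its monodromies
around the components of $D$ are. This notion, like the space of
logarithmic symmetric differentials, does not depend on $\Xb$.

\begin{theorem}[\cite{GS} for projective $X$; \cite{BDDM,DeM,BBT}]
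\label{existence}
Let $\rho:\pi_1(X) \to GL_r(K)$ be semisimple and
quasi-unipotent. After a finite extension of $K$, there is a locally
Lipschitz, $\rho$--equivariant, pluriharmonic map $u$ from the
universal cover of $X$ to $\B$. Its restriction to every algebraic
curve is harmonic and of finite energy. The $\varphi_i$ are
holomorphic on the regular locus, and each $s_k(u)$ extends to a
section of $\on{Sym}^k\Omega^1_{\Xb}(\log D)$.
\end{theorem}

The $\varphi_i$ are the branches of a subvariety of the logarithmic
cotangent bundle which is finite over $\Xb$. Taking a Galois closure
and resolving, we obtain a generically finite surjection $\Xb{}' \to
\Xb$, with $\Xb{}'$ smooth and projective, on which they are
single-valued logarithmic forms. Finiteness of the energy on curves
forces their residues to vanish. Thus
\begin{equation} \label{holomorphic}
\varphi_1,\dots,\varphi_r \in H^0(\Xb{}',\Omega^1).
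\end{equation}
In particular, the residues of the $\varphi_i$ along each component of
$D$ vanish. So $s_k(u)$ restricts to a symmetric differential on each
open stratum of $(\Xb,D)$.

\subsection{Curves}

Let $Y$ be a smooth affine curve and $\tau$ a quasi-unipotent local
system on $Y$. Call a $\tau$--equivariant harmonic map \emph{tame} if
$|du|=O(|q|^{\epsilon-1})$, for some $\epsilon>0$, in a local
coordinate $q$ at each puncture.

\begin{lemma} \label{curves}
Tame maps exist, and they all have the same differentials $s_k(u)$,
which we denote by $s_k(\tau)$. These are logarithmic. They are
additive in short exact sequences, commute with \'etale pullback, and
do not change when $\tau$ is twisted by a character of finite
order. They vanish for all $k$ if and only if $\tau$ is $p$--bounded.
\end{lemma}

\begin{proof}
\emph{Uniqueness.} Let $u_0,u_1$ be tame. Their energies are finite
and their distance is bounded. Let $m$ be their pointwise
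midpoint. Choose compactly supported functions $\chi:Y \to [0,1]$,
equal to $1$ on sets exhausting $Y$, with $\int|d\chi|^2 \to
0$. Moving from $u_0$ towards $u_1$ by the fraction $\chi/2$ gives
equivariant maps which agree with $u_0$ off a compact set, and whose
energies tend to $E(m)$. A harmonic map minimizes energy under such
variations, so $E(u_0) \leq E(m)$. Likewise $E(u_1) \leq E(m)$.

By \eqref{convex}, the squared metric derivative of $m$ along $\xi$ is
almost everywhere at most
\[
\tfrac12|a_{u_0}(\xi)|^2+\tfrac12|a_{u_1}(\xi)|^2
-\tfrac14|a_{u_0}(\xi)-a_{u_1}(\xi)|^2 .
\]
Integrating gives $a_{u_0}=a_{u_1}$, so $s_k(u_0)=s_k(u_1)$. Extending
$K$ embeds $\B$ as a closed convex subset of the larger building. This
preserves harmonic maps and their speeds.

\emph{Existence.} Theorem \ref{existence} and \eqref{holomorphic} give
a tame map $u$ for $\tau^{ss}$. Cut $Y$ along disjoint arcs between
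punctures to obtain a fundamental polygon $\Pi$, whose side pairings
$\gamma_j$ freely generate $\pi_1(Y)$. The set $u(\Pi)$ is
bounded. Conjugating by block scalar matrices, we may assume that the
$\tau(\gamma_j^{\pm1})$ are so close to the
$\tau^{ss}(\gamma_j^{\pm1})$ that they act in the same way on
$u(\Pi)$. The $\tau$--equivariant extension of $u|_\Pi$ is then
locally a translate of $u$. It is tame and has the same differentials.

Thus $s_k(\tau)=s_k(\tau^{ss})$. The direct sum of norms embeds a
product of buildings as a closed convex subset, which gives
additivity. Pullback preserves tameness, and roots of unity act
trivially on $\B$. Finally, all $s_k$ vanish exactly when the tame map
for $\tau^{ss}$ can be taken constant, that is, when $\tau^{ss}$ fixes
a norm.
\end{proof}

\subsection{Specialization to the boundary}

Let $\rho$ be quasi-unipotent on $X$. Put $s_k(\rho)=s_k(u)$, where
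$u$ is given by Theorem \ref{existence} for $\rho^{ss}$. If all
$s_k(\rho)$ vanish, then $u$ is constant and $\rho$ is $p$--bounded.

Let $\widehat X \to \Xb$ be the real oriented blow-up along the
components of $D$. It is homotopy equivalent to $X$, and is a
principal torus bundle over each open stratum. Let $h:Y \to \Xb$ be a
morphism from a smooth affine curve into one open stratum, possibly
$X$ itself. It has a continuous lift $\widehat h:Y \to \widehat X$,
and we define the \emph{nearby local system}
\[
\psi_h\rho=\widehat h^*\rho .
\]
Changing the lift multiplies its monodromy by local monodromies around
$D$ which commute with it. This only twists the composition factors by
characters of finite order. The local fundamental groups of $X$ at
points of $D$ are abelian and act quasi-unipotently, so $\psi_h\rho$
is quasi-unipotent.

\begin{proposition} \label{specialization}
$s_k(\psi_h\rho)=h^*s_k(\rho)$. In particular, $s_k(\rho)$ does not
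depend on the choice of $u$, and commutes with pullback.
\end{proposition}

\begin{proof}
We may assume that $\rho$ is semisimple. If $h$ is constant, both
sides vanish. Otherwise replace $\Xb$ by $\Xb{}'$, and $Y$ by a finite
\'etale cover of an open subset. We may then assume that the
$\varphi_i$ are holomorphic forms on $\Xb$ and that $h$ is an
immersion.

The map $u$ is now Lipschitz for the pullback of a smooth metric on
$\Xb$. Since $\B$ is complete, $u$ extends continuously to the
universal cover of $\widehat X$, and the extension is locally constant
on the fibers over $\Xb$. Put $v=u \circ \widehat h$. This map is
equivariant for $\psi_h\rho$, and Lipschitz for a smooth metric on the
completion of $Y$.

On a small disk in $Y$, translate $h$ by small general vectors in
algebraic local coordinates. We obtain holomorphic disks $h_\nu \to h$
which lie on algebraic curves in $X$ and meet the singular set of $u$
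in measure zero. The maps $u \circ h_\nu$ are harmonic and uniformly
Lipschitz, and they converge uniformly to $v$. Hence $v$ is harmonic,
and the energy densities converge weakly \cite[Theorem
3.11]{KS2}. Thus $v$ is tame. If $b(\xi)$ denotes the decreasing
rearrangement of $(\re h^*\varphi_i(\xi))_i$, then $|a_v|^2$ and
$|b|^2$ have the same average over unit vectors almost everywhere.

By \eqref{triangle}, the vector distance between the endpoints of the
image under $u \circ h_\nu$ of a segment is dominated by the integral
of the speed. Letting $\nu \to \infty$ and differentiating gives
$a_v(\xi) \preceq b(\xi)$ at the regular points of $v$. The equality
of averages now forces $|a_v|=|b|$, and hence $a_v=b$. By Lemma
\ref{curves}, $s_k(\psi_h\rho)=s_k(v)=h^*s_k(\rho)$.

The last assertion follows by restricting to curves in $X$.
\end{proof}

\section{Cabling} \label{Cabling}

For $n \geq 2$, let $X_n$ be the space of distinct points
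$(x,z_1,\dots,z_n)$ of $\C$ modulo translation. Its fundamental group
is the pure braid group $P_{n+1} \subset B_{n+1}$. The functions
\[
y_j=\frac{1}{x-z_j}
\]
identify $X_n$ with the complement in $\C^n$ of the hyperplanes
$y_i=0$ and $y_i=y_j$.

\begin{lemma} \label{polynomial}
Let $s$ be a logarithmic symmetric differential of degree $k$ on
$X_n$. Its value on the vector field $\partial_x$ is a polynomial of
degree at most $k$ in $y_1,\dots,y_n$.
\end{lemma}

\begin{proof}
The field $\partial_x=-\sum y_j^2\,\partial_{y_j}$ is tangent to all
the removed hyperplanes. So $s(\partial_x)$ is regular at their
generic points, and is therefore a polynomial. At the generic point of
the hyperplane at infinity of $\mathbb{P}^n$, the field
$y_1^{-1}\partial_x$ is regular and tangent to that hyperplane. So the
pole there has order at most $k$.
\end{proof}

From now on, $Y$ is the cover of $\C \setminus \{0,1\}$ on which
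$\sqrt{x}$ and $\sqrt{1-x}$ are defined. It has genus zero. For
$a+b=n$ with $a,b \geq 1$, fix $z_1,\dots,z_a$ in a small disk around
$0$, and the other $z_j$ in a small disk around $1$. Letting $x$ move
outside these disks gives a homomorphism
\[
c_{a,b}:\pi_1(Y) \longrightarrow P_{n+1}.
\]

\begin{proposition} \label{key}
Let $\tau_1,\dots,\tau_m$ be quasi-unipotent local systems on $Y$. For
each even $n$, let $d_n>0$, and let $\rho_n$ be a quasi-unipotent
local system on $X_n$ whose isomorphism class is invariant under
permutations of the $z_j$. Suppose that for odd $a,b$ with $a+b=n$,
the local system $c_{a,b}^*\rho_n$ has the composition factors of a
direct sum of finite order twists of the $\tau_i$, in which $\tau_i$
is used $\mu_i(a,b)$ times. Suppose also that
\[
\mu_i(a,b)/d_{a+b} \longrightarrow w_i \qquad \text{as } \min(a,b) \to \infty .
\]
Then $\tau_i$ is $p$--bounded whenever $w_i>0$.
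\end{proposition}

\begin{proof}
Fix $k \geq 1$ and put $R_n=s_k(\rho_n)(\partial_x)$. By Lemma
\ref{polynomial} and Proposition \ref{specialization}, this is a
symmetric polynomial of degree at most $k$ in the $y_j$. Write it as a
polynomial of degree at most $k$ in the power sums $\sum_j y_j^e$, $e
\geq 1$. For $t \in [0,1]$, let $F_n(t,x)$ be obtained from
$d_n^{-1}R_n$ by the substitution
\[
\sum_j y_j^e \longmapsto n\,t\,x^{-e}+n\,(1-t)\,(x-1)^{-e}.
\]
Then $F_n$ has degree at most $k$ in $t$. Moreover, $F_n(1,x)$ is a
polynomial of degree at most $k$ in $1/x$, and $F_n(0,x)$ is one in
$1/(x-1)$.

Shrink the two clusters of points to $0$ and $1$, keeping their shapes
fixed. In the limit, $x$ traces a curve $h$ in an open stratum of the
Fulton--MacPherson compactification, and
$\psi_h\rho_n=c_{a,b}^*\rho_n$. Proposition \ref{specialization} and
Lemma \ref{curves} give, for odd $a$,
\begin{equation} \label{compare}
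F_n(a/n,x)\,dx^k=\sum_i \frac{\mu_i(a,n-a)}{d_n}\,s_k(\tau_i)
\qquad \text{on } Y.
\end{equation}

Write $\sum_i w_i\,s_k(\tau_i)=\sigma\,dx^k$, and fix a point of
$Y$. Choose $k+1$ sequences of odd integers $a$ such that the ratios
$a/n$ tend to $k+1$ distinct points of $(0,1)$. By \eqref{compare},
$F_n(a/n,x) \to \sigma$ along each sequence. Lagrange interpolation
then shows that $F_n(t,x) \to \sigma$ for \emph{every} $t \in [0,1]$.

Taking $t=1$, we find that $\sigma$ is a polynomial in $1/x$. Taking
$t=0$, it is a polynomial in $1/(x-1)$. Hence $\sigma$ is
constant. Since $\sigma\,dx^k$ is logarithmic at infinity, $\sigma=0$.

At a general point of $Y$, write the branches belonging to $\tau_i$ as
$\lambda_{ij}\,dx$. We have shown that
$\sum_{i,j}w_i\lambda_{ij}^k=0$ for all $k \geq 1$. By the Vandermonde
determinant, every nonzero value of the $\lambda_{ij}$ has total
weight zero. As the $w_i$ are nonnegative, $\lambda_{ij}=0$ whenever
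$w_i>0$. Lemma \ref{curves} completes the proof.
\end{proof}

\begin{proposition} \label{small}
If $\Sigma$ is a four-holed sphere or a one-holed torus, the
representation $\End Z(\Sigma;M)$ of $\Mod(\Sigma)$ is $p$--bounded
for every $M$.
\end{proposition}

\begin{proof}
For even $n$ we consider two labelled surfaces $\Sigma_n$, on each of
which $B_{n+1}$ acts by mapping classes.
\begin{enumerate}
\item[(i)] $\Sigma_n$ is a disk with $n+1$ holes. The holes are
labelled by $W=\bigoplus_i S_i$, and the outer circle by $Q$.
\item[(ii)] $\Sigma_n$ is the double cover of a disk branched at $n+1$
points. Its one boundary circle is labelled by $Q$. Braids act by
their lifts fixing the boundary.
\end{enumerate}
Since $H^2(B_{n+1},\Z)=0$, (Z1) gives a linear representation of
$B_{n+1}$ on $Z(\Sigma_n)$. After twisting by a character we may
assume that it has determinant one. Let $\rho_n$ be its restriction to
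$P_{n+1}$, which is invariant under permutations. Each local monodromy
of $X_n$ has a power which is a multitwist of $\Sigma_n$. By Lemma
\ref{basic}(1) and the normalization of the determinant, $\rho_n$ is
quasi-unipotent.

Let $a,b$ be odd. Remove from $\Sigma_n$ the parts lying over the two
small disks, and call the remaining surface $T$. In case (i), $T$ is a
four-holed sphere. In case (ii), $T$ is a three-holed torus, and the
removed parts have genus $(a-1)/2$ and $(b-1)/2$. In both cases the
mapping classes $c_{a,b}(\gamma)$ are supported in $T$. In case (ii)
this holds because a loop in $Y$ winds an even number of times around
each of $0$ and $1$, and so does not exchange the sheets over either
disk. The resulting homomorphism $\pi_1(Y) \to \Mod(T)$ does not
depend on $a$ and $b$.

By (Z3) and (Z4), $c_{a,b}^*\rho_n$ is a linear lift of the projective
representation
\[
Z(T;Q,W,W^{\boxtimes a},W^{\boxtimes b}), \qquad \text{respectively} \qquad
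Z(T;Q,H^{\boxtimes (a-1)/2},H^{\boxtimes (b-1)/2}).
\]
Replace the last two labels by $S_i$ and $S_j$, and let $\tau_{ij}$ be
a lift of determinant one of the resulting projective representation
of the free group $\pi_1(Y)$. It is quasi-unipotent, again by Lemma
\ref{basic}(1).

By Lemma \ref{basic}(2), composition series of the last two labels
give a filtration of $c_{a,b}^*\rho_n$. Each quotient is
quasi-unipotent, and is a twist of some $\tau_{ij}$ by a
character. For a nonzero quotient, this character sends the loops
around the punctures to roots of unity. These loops generate
$\pi_1(Y)$, so the character has finite order.

Lemma \ref{PF}, applied to $W$ and to $H$, now verifies the hypothesis
of Proposition \ref{key}. We take $d_n=d^n$ in case (i) and
$d_n=d^{n/2-1}$ in case (ii), and the limiting weight of $\tau_{ij}$
is $w_iw_j$. We conclude that all $\tau_{ij}$ are $p$--bounded in case
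(i), and that $\tau_{00}$ is $p$--bounded in case (ii).

Now let $\Sigma$ and $M$ be as in the statement. The module $M$ is a
quotient of a sum of copies of $Q^{\otimes 4}$, respectively $Q$. By
left exactness we may assume that all labels are $Q$. Take a lift of
determinant one of the projective action of $\pi_1(Y)$. For the torus,
it is a finite order twist of $\tau_{00}$, by (Z2). For the sphere, it
has a filtration whose quotients are finite order twists of summands
of the $\tau_{ij}$. So it is $p$--bounded in both cases.

Finally, the image of $\pi_1(Y)$ and the boundary twists generate a
subgroup of finite index in $\Mod(\Sigma)$. The boundary twists are
central and act quasi-unipotently on $\End Z$.
\end{proof}

\section{Integrality of the monodromy} \label{Integrality}

Let $\Sigma$ have genus $g$ and $n$ boundary circles, with $3g-3+n
\geq 1$. Cutting $\Sigma$ along all but one of the curves of a pants
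decomposition leaves one four-holed sphere or one-holed torus, which
we call an \emph{elementary piece}. These systems of curves correspond
to the one-dimensional strata of $\Mb$, whose closures are the
\emph{F--curves}. We use the standard fact that the F--curves span the
space of one-cycles on $\Mb$ modulo numerical equivalence (see
\cite{GKM}). The use of the Albanese map in the next proof follows
\cite{Ka}.

\begin{proposition} \label{Fcurves}
Let $\rho$ be a representation of $\Mod(\Sigma)$ in which all Dehn
twists are quasi-unipotent. If its restriction to $\Mod(\Sigma')$ is
$p$--bounded for every elementary piece $\Sigma'$, then $\rho$ is
$p$--bounded.
\end{proposition}

\begin{proof}
Choose a good compactification $X \subset \Xb$ with a generically
finite surjection $f:\Xb \to \Mb$ such that $f|_X$ lifts to
$\Ngn$. The image of $\pi_1(X)$ and the boundary twists generate a
subgroup of finite index in $\Mod(\Sigma)$. So it suffices to treat
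the pullback of $\rho$ to $X$. This pullback is quasi-unipotent, since
the local monodromies are multitwists. By \eqref{holomorphic}, after
replacing $\Xb$ and shrinking $X$ we have $s_k(\rho)=\sum\varphi_i^k$
with $\varphi_i \in H^0(\Xb,\Omega^1)$.

Let $\Phi$ be the union of the F--curves, and let $C$ be an
irreducible curve in $f^{-1}(\Phi)$. Let $h$ be the inclusion of a
smooth affine open subset of $C$ lying in one stratum of $\Xb$, over
which the stable curves have constant topological type. The mapping
classes through which $\psi_h\rho$ is defined preserve the system of
vanishing cycles. This system is a pants decomposition with at most
one curve omitted. So each of these mapping classes has a power which
is the product of an element of $\Mod(\Sigma')$, for an elementary
piece $\Sigma'$, and a multitwist commuting with it. Thus $\psi_h\rho$
is $p$--bounded. By Lemma \ref{curves} and Proposition
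\ref{specialization}, all $\varphi_i$ vanish on $C$.

Let $A$ be the quotient of the Albanese variety of $\Xb$ by the
largest abelian subvariety on which all $\varphi_i$ vanish. Let
$\alpha:\Xb \to A$ be the induced map. The $\varphi_i$ are pulled back
from $A$, and $\alpha$ contracts every curve on which they all
vanish. Hence $\alpha(f^{-1}(\Phi))$ is a nonempty finite set.

Suppose that $\alpha$ is not constant. Choose $x \in \Xb$ at which $f$
is quasi-finite, with $\alpha(x)$ outside this finite set. Choose a
hypersurface section of $A$ through $\alpha(x)$ which misses the
finite set. Its preimage is a divisor, and a component through $x$
maps onto a divisor of $\Mb$ disjoint from $\Phi$. The coarse moduli
space is projective and $\Q$--factorial, so we have a nonzero
effective divisor which is numerically trivial. This is
impossible. Thus $\alpha$ is constant, all $\varphi_i$ vanish, and
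$\rho$ is $p$--bounded.
\end{proof}

\begin{theorem} \label{main}
Let $V$ be strongly finite, $G$ a finite group of automorphisms of
$V$, and $\mathbb{M}$ a collection of twisted modules with monodromies
$\mathbf{m}$. Consider the orbifold KZ connection on the vector bundle
$\HG$ over a connected component of $\NG$.
\begin{enumerate}
\item The ratio of any two eigenvalues of any monodromy operator is an
algebraic unit.
\item Let $\mc{H}'$ be a composition factor of rank $r$. There are a
number field $E$ and a basis of a fiber of $\mc{H}'$ in which the
projective monodromy is represented by matrices in $SL_r(\mc{O}_E)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\rho=\End Z(\Sigma;\mathbb{M})$, where the $M_i$ are viewed as
$U$--modules. Dehn twists are quasi-unipotent by Lemma \ref{basic}. If
$3g-3+n=0$, every mapping class is a multitwist. Otherwise, (Z3) and
Proposition \ref{small} show that $\rho$ is $p$--bounded on every
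elementary piece, and Proposition \ref{Fcurves} applies. In both cases
$\rho$ is $p$--bounded.

This holds for every $p$ and every isomorphism $\C \cong \Qb_p$. A
complex number which has absolute value $1$ under all these
isomorphisms is an algebraic unit. This proves (1) for
$\mc{H}_U(\mathbb{M})$, and Lemma \ref{quotient} gives it for $\HG$.

For (2), let $\Gamma \subset SL_r(\C)$ be the preimage of the
projective monodromy group of $\mc{H}'$. It is finitely generated and
irreducible. The $r$--th power of an eigenvalue of an element of
$\Gamma$ is a product of ratios of its eigenvalues. So all traces on
$\Gamma$ are algebraic integers. Such a group is conjugate into
$GL_r(\mc{O}_E)$ for some number field $E$ \cite[\S 2]{Ba}.
\end{proof}

\begin{remark}
In the untwisted case, the vertex algebra enters only through
(Z1)--(Z4), the finiteness and rigidity of $\mc{C}(U)$, and the fact
that twists have roots of unity as eigenvalues. These properties hold
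for the mapping class group representations of any modular category
over $\C$, semisimple or not \cite{Ly,E}. So the conclusions of
Theorem \ref{main} hold for those representations as well.
\end{remark}

\section{Hodge and Galois structures} \label{Structures}

\begin{theorem} \label{hodge}
Let $V$ be strongly rational. The local system defined by $\HG$ on
$\lambda^{\times}$ is semisimple, is defined over the ring of integers
of a number field, and is a complex direct factor of a polarizable
variation of $\Z$--Hodge structure.
\end{theorem}

\begin{proof}
The algebra $U$ is strongly rational. By \cite{DW}, its conformal
blocks form the modular functor of a modular fusion category. Let
$\mc{L}$ be the local system defined by $\mc{H}_U(\mathbb{M})$ on
$\lambda^{\times}$ over $\Ngn$. By \cite{Go1,Go2}, $\mc{L}$ is
semisimple and underlies a polarizable complex variation of Hodge
structure. The same holds for its conjugates under $\on{Aut}(\C)$,
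which come from the conjugate categories.

The fundamental group of $\lambda^{\times}$ is generated by the loop
in the fiber and by lifts of Dehn twists. These act with finite order
\cite{Va,AM}, so $\det \mc{L}$ has finite order. Theorem \ref{main}(1)
for $U$ then shows that all eigenvalues of the monodromy of $\mc{L}$
are algebraic units.

By Lemma \ref{quotient}, our local system is a direct summand of the
semisimple local system $\eta^*\mc{L}$. So each of its irreducible
summands is defined over a ring of integers \cite{Ba}, and all Galois
conjugates of that summand underlie polarizable complex variations of
Hodge structure. A local system with these two properties is a direct
factor of a polarizable variation of $\Z$--Hodge structure, by
restriction of scalars as in the proof of \cite[Theorem 5]{Si}.
\end{proof}

Fix a prime $\ell$ and an isomorphism $\C \cong \Qb_\ell$. A
semisimple local system whose eigenvalues are algebraic units
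preserves an $\ell$--adic lattice. On a variety defined over $\Qb$, it
is therefore the same thing as an \'etale local system.

\begin{theorem} \label{galois}
Let $V$ be strongly finite. Every composition factor of $\End\HG$ on a
component of $\NG$ is an \'etale $\Qb_\ell$--local system, and
descends to a model of that component over a number field.
\end{theorem}

\begin{proof}
Let $\rho$ be the semisimplification of $\End
Z(\Sigma;\mathbb{M})$. Replace the $\rho_n$ and $\tau_{ij}$ of
Proposition \ref{small} by their semisimplifications. By Theorem
\ref{main}, all these local systems are \'etale. We first show that
every conjugate ${}^\sigma\rho$, $\sigma \in \on{Gal}(\Qb/\Q)$, again
has algebraic units as eigenvalues. Here $\sigma$ acts on the
varieties, and not on the coefficients.

Conjugation preserves quasi-unipotence and characters of finite
order. It also commutes with the formation of nearby local
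systems. Indeed, suppose that $h$ is defined over $\Qb$, and that the
lift $\widehat h$ is given by algebraic trivializations of the normal
bundles, which exist after shrinking the curve. Then $\psi_h$ is the
tame specialization functor of the \'etale theory \cite[\S 15]{De}.

It follows that the ${}^\sigma\rho_n$ and ${}^\sigma\tau_{ij}$ satisfy
the hypothesis of Proposition \ref{key}, with the same
multiplicities. Let $\tau$ be the sum of the $\tau_{ij}$ of positive
weight from both cases of Proposition \ref{small}. Then
${}^\sigma\tau$ is $p$--bounded, for every $p$ and every isomorphism
$\C \cong \Qb_p$.

Take a good compactification of $\Ngn$ over $\Q$ which maps to the
coarse space of $\Mb$. Over each F--curve choose a curve $h$ in it,
defined over $\Qb$ and covering an open subset of $Y$. The proofs of
Propositions \ref{small} and \ref{Fcurves} show that, after a further
finite cover, the composition factors of $\psi_h\rho$ are finite order
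twists of composition factors of the pullback of $\End\tau$. Hence
${}^\sigma(\psi_h\rho)$ is $p$--bounded. This is the nearby local
system of ${}^\sigma\rho$ along ${}^\sigma h$, which dominates the
same F--curve. Its monodromy and the twists about the vanishing cycles
and boundary circles generate a group containing a finite index
subgroup of the corresponding $\Mod(\Sigma')$. So Proposition
\ref{Fcurves} applies to ${}^\sigma\rho$, and its eigenvalues are
algebraic units. When $3g-3+n=0$ this follows from quasi-unipotence
alone.

A finitely generated group has only countably many semisimple
representations with algebraic traces. Hence the Galois orbit of
$\rho$ is countable. The stabilizer of the character of $\rho$ is
closed, so by Baire's theorem it is open. A smaller open subgroup
fixes the given component of $\NG$ and each composition factor of
$\eta^*\rho$ on it. By Lemma \ref{quotient}, these include the
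composition factors of $\End\HG$. Finally, an irreducible
$\ell$--adic local system with open stabilizer extends to a model over
a number field, as in the proof of \cite[Theorem 4]{Si}.
\end{proof}

\noindent {\bf Note:} By a theorem of Petrov \cite{P}, the projective
representations obtained in Theorem \ref{galois} satisfy the
hypotheses of the relative Fontaine--Mazur conjecture. That conjecture
therefore predicts that they are of geometric origin, whether or not
$V$ is rational.

\end{document}
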